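\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}{\overline}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{Sampling Vertices with Few Random Bits:\\ Pseudorandom Generators for Graph Sketches\\ and Polynomial Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
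Many graph streaming algorithms give each vertex an independent random label and add up one contribution per edge, determined by the labels of its endpoints. Storing the labels takes $\Omega(n)$ bits, and Nisan's generator does not apply because every label is read many times. Ashvinkumar, Assadi, Deng, Gao, and Wang met this obstacle when testing structural balance and overcame it for a parity counter.

We remove the obstacle in general. For every such sketch with an $S$-bit state and $b$-bit labels, an explicit seed of $O((S+b+\log(n/\eps))\log^2 n)$ bits reproduces the distribution of the state up to total variation distance $\eps$. The sketch may add in any commutative monoid, and the result extends to hypergraphs and to multiple passes.

The same construction fools polynomial threshold functions of every constant degree $d$ with seed length $\log^{d-1}n\cdot\widetilde O(\log(n/\eps))$, over the Boolean cube and under every other product distribution. To our knowledge, no explicit generator with seed length $\polylog(n/\eps)$ was known on the cube for any $d\ge2$. For $\eps=1/\poly(n)$, the best previous seed length we know of is $2^{O(\sqrt{\log n})}$.
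\end{abstract}

\section{Introduction}

A complete graph with positive and negative edges is \emph{balanced} if its vertices split into two camps, with positive edges inside the camps and negative edges between them. Ashvinkumar, Assadi, Deng, Gao, and Wang~\cite{AAD23} showed that balance can be tested in one pass over the edges with $O(\log n)$ bits of memory. Their algorithm samples a random vertex set and counts the negative edges inside it modulo two. The counter is small. The difficulty is to remember which vertices were sampled.

When a sketch attaches its randomness to \emph{edges}, this difficulty has a standard solution due to Indyk~\cite{Ind06}. The state of a sketch does not depend on the order of the stream. One may therefore analyze an order in which each random bit is read once, and use Nisan's pseudorandom generator (PRG)~\cite{Nis92}. When the randomness is attached to \emph{vertices}, no such order exists in general. The authors of~\cite{AAD23} found two ways around this. The first observes that their counter is a quadratic polynomial over $\mathbb F_2$, for which good PRGs are known. The second redesigns the sampler, with separate cases for low and high degrees, until Nisan's generator applies. They proposed the second with a view to problems that lack the algebraic structure. Both arguments, however, concern one parity.

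The general problem already contains a long-standing question in pseudorandomness. The total weight of the edges inside a random vertex set is a real quadratic polynomial in $n$ random bits, and comparing it with a number gives a \emph{polynomial threshold function} (PTF). We thus have two tasks:
\begin{itemize}
\item \textbf{Derandomizing vertex sampling:} generate the labels of all vertices from a short seed, while preserving the distribution of every small sketch.
\item \textbf{Fooling threshold functions:} generate $n$ bits from a short seed, while preserving the acceptance probability of every low-degree PTF.
\end{itemize}
Random functions accomplish both tasks with short seeds, but they cannot be stored or evaluated efficiently. This leads to our question: \emph{can explicit generators handle vertex randomness with only polylogarithmic overhead, as they handle edge randomness?}

\subsection{Our Contributions}

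\paragraph{A generator for local tests.}
Our main result concerns functions that combine any number of terms, each reading at most $d$ of the $n$ labels. The terms may be added in a commutative monoid with $W$ elements, or multiplied as complex numbers of modulus at most one. A label may occur in any number of terms.

\begin{result}[Informal statement of Theorem~\ref{thm:main}]\label{res:main}
An explicit generator with seed length $O(\log n)^d\cdot(b+\log(nW/\eps))$ fools all such functions of $n$ labels of $b$ bits with error $\eps$.
\end{result}

The proof is elementary. Its only outside ingredient is a small-bias sample space.

\paragraph{Derandomizing vertex sampling.}
Each label can be recomputed from the seed in space proportional to the seed length. This gives an analogue of Indyk's argument for vertices.

\begin{result}[Informal statement of Theorem~\ref{thm:stream}]\label{res:stream}
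Every $S$-bit graph sketch with independent $b$-bit vertex labels can be run with $O((S+b+\log(n/\eps))\log^2n)$ additional bits, including all of its label randomness. On every input, its state changes by at most $\eps$ in total variation distance.
\end{result}

The result covers linear sketches over any abelian group, as well as sketches that take minima, maxima, or unions. It needs no change to the sketch or to its analysis. Linear dependence on $S$ is necessary (Proposition~\ref{prop:lb}).

\paragraph{Fooling threshold functions.}
A degree-$d$ PTF is a function $\one[q(x)\ge0]$, where $q$ is a real polynomial of degree at most $d$. There is no restriction on its coefficients.

\begin{result}[Informal statement of Theorem~\ref{thm:ptf}]\label{res:ptf}
For every constant $d$, an explicit generator with seed length $O(\log^{d-1}n\cdot\log(n/\eps)\cdot(\log\log(n/\eps))^2)$ fools degree-$d$ PTFs with error $\eps$. This holds for uniform bits, for Gaussians, and for every other product distribution.
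\end{result}

The table compares explicit generators on the Boolean cube, with $d\ge 2$ constant.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\hline
Reference & Degree & Seed length\\ \hline
Diakonikolas, Kane, and Nelson~\cite{DKN10} & $2$ & $\log n\cdot\poly(1/\eps)$\\
Meka and Zuckerman~\cite{MZ13} & $d$ & $\log n/\eps^{O(d)}$\\
Kabanets and Lu~\cite{KL18} & $d$ & $2^{O(\sqrt{d\log n})}\log^2(1/\eps)$\\
Kane and Rao~\cite{KR18} & $2$ & $O(\log n+(1/\eps)^{o(1)})$\\
This paper & $d$ & $\log^{d-1}n\cdot\widetilde O(\log(n/\eps))$\\ \hline
\end{tabular}
\end{center}
The improvement is in the regime of small error. For constant $\eps$, earlier generators have the shorter seed $O(\log n)$. Our generator also fools polynomials in bits modulo any integer, with a seed length that does not depend on the modulus (Corollary~\ref{cor:mod}).

\subsection{Our Techniques}

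\paragraph{Cutting the vertex set.}
Split the labels into two halves $x$ and $y$. A product of local terms then has the form
\[
F(x,y)=f(x)\,g(y)\,K(x,y),
\]
where $K$ collects the terms that cross the cut. Once $y$ is fixed, each crossing term reads at most $d-1$ labels of $x$, and symmetrically. Hence the rows and columns of the matrix $K$ are tests of degree $d-1$. For graphs, this is the observation that lets~\cite{AAD23} apply Nisan's generator across a cut. The terms inside the halves, however, still have degree $d$. Giving the halves independent seeds doubles the seed length at every level of recursion.

\paragraph{Recycled seeds and fresh seeds.}
The generator of Impagliazzo, Nisan, and Wigderson~\cite{INW94} avoids the doubling by taking the two seeds to be neighbors in an expander. This works if $K$ is an inner product of short vectors, which a general $K$ is not. We let each half be the XOR of two strings:
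\begin{enumerate}
\item the output of a degree-$d$ generator on a \emph{recycled} seed, as in~\cite{INW94};
\item the output of a degree-$(d-1)$ generator on a \emph{fresh}, independent seed.
\end{enumerate}
To analyze this, split $K$ into its large and small singular values. The large part is an inner product of short vectors, so recycling is safe for it. The small part has little correlation with any product $f(x)g(y)$ under the uniform distribution.

The key step (Lemma~\ref{lem:factor}) is that the same remains true for \emph{every fixed value} of the recycled seeds. The correlation is controlled by inner products of rows and of columns. These are combinations of degree-$(d-1)$ tests with bounded coefficients, so the fresh seeds fool them. Each level of recursion therefore costs two seeds of degree $d-1$ and one expander step.

\paragraph{Origins of the ideas.}
XORing generators to raise the degree, with a Cauchy--Schwarz analysis, comes from Bogdanov and Viola~\cite{BV10}, Lovett~\cite{Lov09}, and Viola~\cite{Vio09}. Their proofs use the fact that a directional derivative lowers the degree of a polynomial over a field. This fails for XOR-derivatives of real polynomials in bits, and we use cuts instead. The box-norm bound goes back to Babai, Nisan, and Szegedy~\cite{BNS92}. Truncating the spectrum is a form of weak regularity~\cite{FK99}. Transferring a regularity statement to a sparse pseudorandom measure is in the spirit of~\cite{RTTV08,CFZ15}. The passage from Fourier coefficients to thresholds follows Gopalan, Kane, and Meka~\cite{GKM18}. Our contribution is the factorization lemma and the recursion built on it.

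\subsection{Related Work}

For $d=1$, Result~\ref{res:main} follows from~\cite{Nis92,INW94}. Products of one-label terms are the \emph{Fourier shapes} of~\cite{GKM18}, who fool them, and halfspaces, with nearly optimal seed length. We use their generator to save almost one logarithmic factor in Result~\ref{res:ptf}.

For Gaussian inputs, Kane obtained polylogarithmic seed length in degree two~\cite{Kan15}, and seed length subpolynomial in $1/\eps$ in every constant degree~\cite{Kan14}. The Gaussian generators of~\cite{OST20,KM22} depend much better on $d$ than ours, but polynomially on $1/\eps$.

For polynomials over $\mathbb F_2$, the generators of~\cite{BV10,Lov09,Vio09} have shorter seeds than ours. Lovett, Mukhopadhyay, and Shpilka~\cite{LMS13} fool polynomials in bits modulo a fixed prime with logarithmic seed length when the degree and error are constant. For arbitrary moduli and degree at least two, the best earlier bounds we know come from generators for circuits with a symmetric top gate~\cite{LVW93,Vio07,ST18}. These have seed length $2^{O(\sqrt{\log n})}$ at inverse-polynomial error.

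Indyk's argument is a standard tool for graph sketches~\cite{AGM12}. For later streaming work on correlation clustering, of which balance is the two-cluster case, see~\cite{ASW23,LNSW26}.

\section{Preliminaries}

\paragraph{Notation.}
Logarithms are to base two. By adding dummy coordinates, we assume $n=2^\ell\ge2$. Labels lie in $\Sigma=\{0,1\}^b$, and $\oplus$ is bitwise XOR. For $x\in\Sigma^n$ and $A\subseteq[n]$, we write $x_A$ for the restriction of $x$ to $A$. We write $\D$ for the closed complex unit disc, and $\binom{\ell}{\le d}=\sum_{k\le d}\binom{\ell}{k}\le(\ell+1)^d$. For complex vectors, $p\cdot q=\sum_ip_iq_i$, and $\|\cdot\|$ is the Euclidean norm. An expectation with no stated distribution is uniform.

A distribution $\mu$ on a finite set \emph{$\eps$-fools} $F$ if $|\E_{x\sim\mu}F(x)-\E_xF(x)|\le\eps$. A generator $\eps$-fools $F$ if its output on a uniform seed does. A random string $w\in\{0,1\}^r$ is \emph{$\lambda$-biased} if $|\E(-1)^{\langle a,w\rangle}|\le\lambda$ for every nonzero $a$.

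\subsection{Problem Definition}

\begin{definition}[Local test]\label{def:test}
A \emph{$(d,W)$-test} is a function on $\Sigma^n$ of the form
\[
F(x)=\Phi\Big(\sum_{|A|\le d}\varphi_A(x_A)\Big)\cdot\prod_{|A|\le d}f_A(x_A).
\]
Here $A$ ranges over subsets of $[n]$, the sum is taken in a commutative monoid $M$ with at most $W$ elements, and the maps $\varphi_A:\Sigma^A\to M$, $f_A:\Sigma^A\to\D$, and $\Phi:M\to\D$ are arbitrary. A $(d,1)$-test is called a \emph{product test of degree $d$}.
\end{definition}

\begin{observation}\label{obs:closure}
If $F$ is a $(d,W)$-test, then so is $x\mapsto F(x\oplus c)$ for every $c$, and so is every function obtained by fixing some coordinates of $F$. Every $(0,W)$-test is constant. A product of product tests of degree $d$ is a product test of degree $d$.
\end{observation}
\begin{proof}
In each case, combine the terms that read the same set of free coordinates.
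\end{proof}

\begin{definition}[Labeled sketch]\label{def:sketch}
The input is a stream of \emph{items}, fixed in advance. An item is a set of at most $d$ vertices with arbitrary attached data, such as a sign, a weight, or a deletion flag. Each vertex $v$ has a label $x_v\in\Sigma$.

A \emph{$p$-pass labeled sketch with $S$-bit state} works in a commutative monoid $M$ with $|M|\le2^S$. Each pass starts from $0$ and adds one element of $M$ for every vertex and one for every item. The element is determined by that vertex or item, by the labels of the vertices involved, and by the final states of the earlier passes. The \emph{transcript} is the list of the $p$ final states, and the output is a function of the transcript.
\end{definition}

\begin{problem}[Derandomizing vertex sampling]
Generate the labels in small space so that, for every labeled sketch and every stream, the transcript is $\eps$-close in total variation distance to the transcript under independent uniform labels.
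\end{problem}

\begin{problem}[Fooling threshold functions]
Construct an explicit generator with a short seed that $\eps$-fools every degree-$d$ PTF.
\end{problem}

\section{Fooling Local Tests with a Polylogarithmic Seed}\label{sec:main}

\begin{theorem}[Formalization of Result~\ref{res:main}]\label{thm:main}
Let $n=2^\ell$, let $b,d,W\ge1$, and let $\eps\in(0,1/2)$.
\begin{enumerate}
\item[(a)] There is a generator $G:\{0,1\}^r\to\Sigma^n$ that $\eps$-fools every $(d,W)$-test, with
\[
r\le2^{O(d)}\binom{\ell}{\le d}\big(b+\log(nW/\eps)\big).
\]
Any one coordinate of its output can be computed from the seed in $\poly(r)$ time and $O(r)$ bits of space.
\item[(b)] There is an explicit generator that $\eps$-fools every product test of degree $d$, with seed length at most
\[
2^{O(d)}\binom{\ell}{\le d-1}\,\Lambda\log^2\Lambda,\qquad\text{where }\Lambda=b+\log(n/\eps).
\]
\end{enumerate}
\end{theorem}

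We first prove two lemmas about an arbitrary bounded matrix. We then apply them at every node of a binary tree over the coordinates.

\subsection{A Factorization Lemma}

Let $X,Y$ be finite sets, let $K:X\times Y\to\D$, and let $\eta\in(0,1]$. Call a distribution on $X$ \emph{good} if it $\eta^6$-fools the function $x\mapsto K(x,y)\ol{K(x,y')}$ for all $y,y'\in Y$. Call a distribution on $Y$ \emph{good} if it $\eta^6$-fools $y\mapsto K(x,y)\ol{K(x',y)}$ for all $x,x'\in X$.

\begin{lemma}[Factorization Lemma]\label{lem:factor}
There are vectors $p(x)$ for $x\in X$ and $q(y)$ for $y\in Y$, depending only on $K$ and $\eta$, with $\|p(x)\|\le1$ and $\|q(y)\|\le1/\eta$, such that the following holds. For all good distributions $\mu$ on $X$ and $\nu$ on $Y$, and all $f:X\to\D$ and $g:Y\to\D$,
\[
\Big|\E_{x\sim\mu,\ y\sim\nu}f(x)g(y)\big(K(x,y)-p(x)\cdot q(y)\big)\Big|\le3\sqrt\eta,
\]
where $x$ and $y$ are independent.
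\end{lemma}

\begin{proof}
Take a singular value decomposition
\[
K(x,y)=\sum_i\sigma_i\,u_i(x)\,v_i(y),
\]
where $\sigma_i>0$ and the families $(u_i)$ and $(v_i)$ are orthonormal under the \emph{uniform} distributions on $X$ and $Y$. Since $|K|\le1$, Parseval's identity gives, for every $x$ and $y$,
\begin{equation}\label{eq:parseval}
\sum_i\sigma_i^2\le1,\qquad\sum_i\sigma_i^2|u_i(x)|^2\le1,\qquad\sum_i\sigma_i^2|v_i(y)|^2\le1.
\end{equation}
Let $I=\{i:\sigma_i\ge\eta\}$, and set $p(x)=(\sigma_iu_i(x))_{i\in I}$ and $q(y)=(v_i(y))_{i\in I}$. The norm bounds follow from~\eqref{eq:parseval}. Define the residual
\[
R(x,y)=K(x,y)-p(x)\cdot q(y)=\sum_{i\notin I}\sigma_iu_i(x)v_i(y).
\]

\emph{Step 1: the residual is built from rows and columns of $K$.}
We have $\sigma_iu_i(x)=\E_{z\in Y}K(x,z)\ol{v_i(z)}$. Hence
\[
p(x)\cdot q(y)=\E_{z\in Y}K(x,z)\,c_y(z),\qquad\text{where }c_y(z)=\sum_{i\in I}\ol{v_i(z)}\,v_i(y).
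\]
By orthonormality, $\E_z|c_y(z)|\le(\E_z|c_y(z)|^2)^{1/2}=\|q(y)\|\le1/\eta$. So each column $R(\cdot,y)$ is a linear combination of columns of $K$ whose coefficients have total absolute value at most $1+1/\eta\le2/\eta$. In particular, $|R|\le2/\eta$.

The same holds for rows. Indeed,
\[
p(x)\cdot q(y)=\E_{z\in X}K(z,y)\sum_{i\in I}\ol{u_i(z)}\,u_i(x),
\]
and $\sum_{i\in I}|u_i(x)|^2\le1/\eta^2$ by~\eqref{eq:parseval}.

\emph{Step 2: the box norm of the residual is small.}
For any distributions $\mu$ on $X$ and $\nu$ on $Y$, let
\begin{equation}\label{eq:box}
B(\mu,\nu)=\E_{y,y'\sim\nu}\Big|\E_{x\sim\mu}R(x,y)\ol{R(x,y')}\Big|^2=\E_{x,x'\sim\mu}\Big|\E_{y\sim\nu}R(x,y)\ol{R(x',y)}\Big|^2.
\end{equation}
The two expressions agree upon expanding the squares. Write $U$ for the uniform distribution on either set. Orthonormality and~\eqref{eq:parseval} give
\[
B(U,U)=\sum_{i\notin I}\sigma_i^4\le\eta^2.
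\]

Now let $\mu$ and $\nu$ be good. By Step 1, $\mu$ fools $x\mapsto R(x,y)\ol{R(x,y')}$ with error at most $(2/\eta)^2\eta^6=4\eta^4$, for every $y,y'$. This function has modulus at most $4/\eta^2$. Using $\big||a|^2-|a'|^2\big|\le(|a|+|a'|)\,|a-a'|$ in the first expression of~\eqref{eq:box}, we get
\[
|B(\mu,\nu)-B(U,\nu)|\le\frac{8}{\eta^2}\cdot4\eta^4=32\eta^2.
\]
The second expression gives $|B(U,\nu)-B(U,U)|\le32\eta^2$ in the same way. Therefore $B(\mu,\nu)\le65\eta^2$.

\emph{Step 3: the box norm bounds the correlation.}
With $x\sim\mu$ and $y,y'\sim\nu$, two applications of Cauchy--Schwarz give
\begin{align*}
\Big|\E_{x,y}f(x)g(y)R(x,y)\Big|^2
&\le\E_x\Big|\E_yg(y)R(x,y)\Big|^2\\
&=\E_{y,y'}g(y)\ol{g(y')}\,\E_xR(x,y)\ol{R(x,y')}\ \le\ B(\mu,\nu)^{1/2}.
\end{align*}
The correlation is thus at most $65^{1/4}\sqrt\eta\le3\sqrt\eta$.
\end{proof}

\subsection{Recycling a Seed Across a Cut}

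The vectors in Lemma~\ref{lem:factor} do not depend on $\mu$ or $\nu$. This lets us choose the two distributions with correlated seeds.

\begin{lemma}[Recycling Lemma]\label{lem:recycle}
For each $s\in\{0,1\}^r$, let $\mu_s$ and $\nu_s$ be good distributions on $X$ and $Y$. Let $f:X\to\D$ and $g:Y\to\D$, and define
\[
H(s,t)=\E_{x\sim\mu_s,\ y\sim\nu_t}f(x)g(y)K(x,y).
\]
If $w$ is $\lambda$-biased with $\lambda\le\eta^{3/2}$, and $s,t$ are uniform and independent of each other and of $w$, then
\[
\Big|\E_{s,w}H(s,s\oplus w)-\E_{s,t}H(s,t)\Big|\le7\sqrt\eta.
\]
\end{lemma}

\begin{proof}
Let $P(s)=\E_{x\sim\mu_s}f(x)p(x)$ and $Q(t)=\E_{y\sim\nu_t}g(y)q(y)$. Then $\|P(s)\|\le1$ and $\|Q(t)\|\le1/\eta$. Lemma~\ref{lem:factor} gives $|H(s,t)-P(s)\cdot Q(t)|\le3\sqrt\eta$ for every pair $(s,t)$.

Expand $P$ and $Q$ coordinatewise in the Fourier basis of $\{0,1\}^r$. Then
\[
\E_{s,w}P(s)\cdot Q(s\oplus w)-\E_{s,t}P(s)\cdot Q(t)=\sum_{a\ne0}\widehat P(a)\cdot\widehat Q(a)\,\E_w(-1)^{\langle a,w\rangle}.
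\]
By Cauchy--Schwarz and Parseval, the right side has modulus at most
\[
\lambda\,\big(\E_s\|P(s)\|^2\big)^{1/2}\big(\E_t\|Q(t)\|^2\big)^{1/2}\le\lambda/\eta\le\sqrt\eta.
\]
Adding the two approximation errors of $3\sqrt\eta$ proves the lemma.
\end{proof}

The next lemma shows that for local tests, being good is a condition of lower degree.

\begin{lemma}\label{lem:cut}
Let $F$ be a $(d,W)$-test with $d\ge1$, and split its coordinates into two groups $x$ and $y$. Then $F(x,y)$ is a sum of at most $W^2$ functions of the form $f(x)g(y)K(x,y)$, where $f,g,K$ take values in $\D$, and all the functions
\[
x\mapsto K(x,y)\ol{K(x,y')}\qquad\text{and}\qquad y\mapsto K(x,y)\ol{K(x',y)}
\]
are $(d-1,W^2)$-tests.
\end{lemma}

\begin{proof}
Sort the sets $A$ of Definition~\ref{def:test} into three classes: those inside the first group (including $\emptyset$), the nonempty ones inside the second group, and those that meet both groups. Let $\varphi_1(x),\varphi_2(y),\varphi_\times(x,y)$ be the sums of the $\varphi_A$ over the three classes. Let $\pi_1(x),\pi_2(y),\pi_\times(x,y)$ be the corresponding products of the $f_A$. Then
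\[
F(x,y)=\sum_{\alpha,\beta\in M}\underbrace{\one[\varphi_1(x)=\alpha]\,\pi_1(x)}_{f(x)}\cdot\underbrace{\one[\varphi_2(y)=\beta]\,\pi_2(y)}_{g(y)}\cdot\underbrace{\Phi\big(\alpha+\beta+\varphi_\times(x,y)\big)\,\pi_\times(x,y)}_{K(x,y)}.
\]
Fix $\alpha,\beta,y,y'$. Every crossing set has at most $d-1$ coordinates in $x$. So $(\varphi_\times(x,y),\varphi_\times(x,y'))$ is a sum, in the monoid $M\times M$, of terms that each read at most $d-1$ coordinates of $x$. Likewise, $\pi_\times(x,y)\ol{\pi_\times(x,y')}$ is a product of $\D$-valued terms that each read at most $d-1$ coordinates of $x$. Thus $K(x,y)\ol{K(x,y')}$ is a $(d-1,W^2)$-test in $x$, with outer map $(m,m')\mapsto\Phi(\alpha+\beta+m)\ol{\Phi(\alpha+\beta+m')}$. The other direction is symmetric.
\end{proof}

\subsection{The Generator: Proof of Theorem~\ref{thm:main}(a)}\label{sec:gen}

\paragraph{Parameters.}
For $0\le i\le d$, let $W_i=W^{2^{d-i}}$, so that $W_d=W$ and $W_{i-1}=W_i^2$. Set $\eps_d=\eps$, and for $i=d,\dots,1$ define
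\[
\eta_i=\Big(\frac{\eps_i}{7nW_i^2}\Big)^2,\qquad\eps_{i-1}=\eta_i^6.
\]
Let $\lambda=\eps_0$. Then $\lambda\le\eta_i^6\le\eta_i^{3/2}$ for every $i\geq 1$. Unrolling the recurrence gives
\begin{equation}\label{eq:lambda}
\log\frac1\lambda=12^d\log\frac1\eps+\sum_{k=0}^{d-1}12^{d-k}\big(\log(7n)+2^{k+1}\log W\big)\le3\cdot12^d\log\frac{7nW}{\eps}.
\end{equation}
Let $h$ be the least integer of the form $2\cdot3^t$ with $2^h\ge n^2(b+h)/\lambda$. Then $h=O(\log(nb/\lambda))$. By Proposition~\ref{prop:bias}, a uniform $z\in\{0,1\}^{2h}$ yields a $\lambda$-biased string $w(z)$ of any required length up to $n^2(b+h)$.

\begin{mdframed}
\textbf{The generator $G_{i,j}$, with output in $\Sigma^{2^j}$, for $0\le i\le d$ and $0\le j\le\ell$.}
\begin{enumerate}
\item If $i=0$, the seed is empty and the output is all zeros.
\item If $i\ge1$ and $j=0$, the seed is one label, which is also the output.
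\item If $i,j\ge1$, the seed is $(s,z,a,a')$. Here $s$ is a seed for $G_{i,j-1}$, the string $z$ has $2h$ bits, and $a,a'$ are seeds for $G_{i-1,j-1}$. The output is the concatenation
\[
\Big(\,G_{i,j-1}(s)\oplus G_{i-1,j-1}(a)\,,\ \ G_{i,j-1}\big(s\oplus w(z)\big)\oplus G_{i-1,j-1}(a')\,\Big).
\]
\end{enumerate}
The final generator is $G=G_{d,\ell}$.
\end{mdframed}

\paragraph{Analysis of the seed length.}
Let $r(i,j)$ be the seed length of $G_{i,j}$. For $i,j\ge1$,
\begin{equation}\label{eq:seed}
r(i,j)+h=\big(r(i,j-1)+h\big)+2\big(r(i-1,j-1)+h\big).
\end{equation}
Define $N(i,j)=\sum_{k\le i}2^k\binom jk$, with $N(-1,j)=0$. By Pascal's rule, $N(i,j)=N(i,j-1)+2N(i-1,j-1)$. Checking the cases $i=0$ and $j=0$, we obtain
\[
r(i,j)+h=h\,N(i,j)+b\,N(i-1,j).
\]
Since $N(i,j)\le3^\ell\le n^2$, all seeds have length at most $n^2(b+h)$, as the choice of $h$ requires. Since $N(d,\ell)\le2^d\binom{\ell}{\le d}$, the claimed bound on $r=r(d,\ell)$ follows from~\eqref{eq:lambda}.

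\paragraph{Analysis of correctness.}
The case $(i,j)=(d,\ell)$ of the following claim is the required guarantee.

\begin{claim}\label{clm:induction}
$G_{i,j}$ fools every $(i,W_i)$-test on $2^j$ coordinates with error at most $(2^j-1)\,\eps_i/n$.
\end{claim}

\begin{proof}
If $i=0$, the test is constant. If $i\ge1$ and $j=0$, the output is uniform. So let $i,j\ge1$, and assume the claim for $(i,j-1)$ and $(i-1,j-1)$. Let $F(x,y)$ be an $(i,W_i)$-test, where $x$ and $y$ are the two halves of its input.

For a seed $s$ of $G_{i,j-1}$, let $\mu_s$ be the distribution of $G_{i,j-1}(s)\oplus G_{i-1,j-1}(a)$ over a uniform $a$. Tests are closed under shifts, and a shift preserves the uniform mean. By induction, therefore, \emph{every} $\mu_s$ fools all $(i-1,W_i^2)$-tests with error at most $\eps_{i-1}=\eta_i^6$.

Let $H(s,t)=\E_{x\sim\mu_s,\,y\sim\mu_t}F(x,y)$. Because $a$ and $a'$ are independent, the mean of $F$ under $G_{i,j}$ is $\E_{s,z}H(s,s\oplus w(z))$. Decompose $F$ by Lemma~\ref{lem:cut}. For each of the at most $W_i^2$ summands, every $\mu_s$ is good on both sides with parameter $\eta_i$. Applying Lemma~\ref{lem:recycle} to each summand gives
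\begin{equation}\label{eq:step}
\Big|\E_{s,z}H(s,s\oplus w(z))-\E_{s,t}H(s,t)\Big|\le7W_i^2\sqrt{\eta_i}=\frac{\eps_i}{n}.
\end{equation}

In $\E_{s,t}H(s,t)$, the two halves are independent. Fix $a$ and the right half. Then $F$ is an $(i,W_i)$-test applied to $G_{i,j-1}(s)$, by Observation~\ref{obs:closure}. By induction, replacing the left half with a uniform string changes the mean by at most $(2^{j-1}-1)\eps_i/n$. We then replace the right half at the same cost. Together with~\eqref{eq:step}, the total error is at most $(1+2(2^{j-1}-1))\,\eps_i/n=(2^j-1)\,\eps_i/n$.
\end{proof}

\paragraph{Analysis of the time and space.}
To compute one coordinate, copy the seed to a scratch tape and follow the recursion. A call on a block $(s,z,a,a')$ needs only the half that contains the coordinate. If this is the right half, the call overwrites $s$ with $s\oplus w(z)$, one bit at a time. It then recurses on two disjoint blocks, namely $s$ and one of $a,a'$. Each leaf XORs its label into the answer.

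The recursion has at most $\binom{\ell}{\le d}\le r+1$ leaves, and each call takes $\poly(r)$ time. The stack has $O(\ell)$ frames of $O(\log r)$ bits. Since $r\ge2h\ell$ and $h\ge\log r$, the total space is $O(r)$. This completes the proof of Theorem~\ref{thm:main}(a).

\subsection{A Shorter Seed for Product Tests: Proof of Theorem~\ref{thm:main}(b)}

Take $W=1$, so that $W_i=1$ for all $i$. Replace each $G_{1,j}$ with the generator of Proposition~\ref{prop:gkm} for error $\eps_1$, and keep the construction for $i\ge2$. Let $\rho\ge b$ bound the seed lengths of the new base generators. By~\eqref{eq:lambda}, we can take $\rho\le2^{O(d)}\Lambda\log^2\Lambda$. Choose $h$ as before, with $\rho$ in place of $b$. Then $h\le2^{O(d)}\Lambda$.

For $i=2$, the proof of Claim~\ref{clm:induction} uses only that $G_{1,j-1}$ has error at most $\eps_1$. So the claim still holds for all $i\ge2$, and the final error is at most $\eps$. Recurrence~\eqref{eq:seed} holds for $i\ge2$, and induction gives $r(i,j)+h\le(\rho+h)\,N(i-1,j)$ for all $i\ge1$. This is at most $n^2(\rho+h)$, as the choice of $h$ requires, and at $(i,j)=(d,\ell)$ it gives the stated bound. \qed

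\section{Derandomizing Vertex Sampling in Graph Streams}

\begin{theorem}[Formalization of Result~\ref{res:stream}]\label{thm:stream}
Let $\eps\in(0,1/2)$. Every $p$-pass labeled sketch with $S$-bit state, $b$-bit labels, and items of at most $d$ vertices can be run with
\[
r=2^{O(d)}\binom{\ell}{\le d}\big(pS+b+\log(n/\eps)\big)
\]
random bits, $O(r)$ additional bits of memory, and $\poly(r)$ additional time per label read. On every stream, its transcript is $\eps$-close in total variation distance to the transcript under independent uniform labels. For graphs, $r=O((pS+b+\log(n/\eps))\log^2n)$.
\end{theorem}

\begin{mdframed}
\textbf{Running a labeled sketch from a short seed.}
\begin{enumerate}
\item Let $W=2^{pS}$. Store a uniform seed for the generator $G$ of Theorem~\ref{thm:main}(a), with parameters $d,W$ and error $\eps/W$.
\item Run the sketch. Whenever it needs the label of $v$, compute coordinate $v$ of $G$ from the seed.
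\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
The resource bounds follow from Theorem~\ref{thm:main}(a). For correctness, fix a stream and a candidate transcript $\tau=(m_1,\dots,m_p)\in M^p$. Let $T_k(x)$ be the sum that pass $k$ would compute with labels $x$ if the earlier passes had ended in $m_1,\dots,m_{k-1}$. By induction on the passes, the actual transcript equals $\tau$ if and only if $T_k(x)=m_k$ for every $k$.

The tuple $(T_1(x),\dots,T_p(x))$ is a sum in $M^p$ of terms that each read at most $d$ labels. Hence the indicator that the transcript equals $\tau$ is a $(d,W)$-test, and its probability changes by at most $\eps/W$. Summing over the at most $W$ transcripts proves the theorem.
\end{proof}

\paragraph{The balance sampler.}
The sampler of~\cite{AAD23} takes a uniform subset $V'$ of the first $n-1$ vertices, and adds the last vertex if $|V'|$ is even. Keep three counters: $|V'|$ modulo two, the number of negative edges inside $V'$, and the number of negative edges between $V'$ and the last vertex. These form a labeled sketch with $b=1$ and $S=O(\log n)$, and they determine the number of negative edges in the sample. So $O(\log^3n)$ bits preserve the entire distribution of that number up to inverse-polynomial error. If only its parity is needed, the $O(\log n)$-bit algorithm of~\cite{AAD23} remains better.

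\section{Fooling Polynomial Threshold Functions}

Every distribution $\mu_v$ on $\mathbb R$ has a nondecreasing quantile function $Q_v:(0,1)\to\mathbb R$ that maps the uniform distribution to $\mu_v$. For a uniform bit, $Q_v(t)=\one[t>1/2]$. Given a product distribution $\mu=\mu_1\times\dots\times\mu_n$, write $Q(t)=(Q_1(t_1),\dots,Q_n(t_n))$. We treat arbitrary functions of $k$ PTFs; Result~\ref{res:ptf} is the case $k=1$.

\begin{theorem}[Formalization of Result~\ref{res:ptf}]\label{thm:ptf}
Let $d,k\ge1$, let $\eps\in(0,1/2)$, and put $\Lambda=k\log(nk/\eps)$. There is an explicit generator $G$ with output in $(0,1)^n$ and seed length
\[
2^{O(d)}\binom{\ell}{\le d-1}\,\Lambda\log^2\Lambda
\]
with the following property. Let $\mu$ be any product distribution on $\mathbb R^n$, and let
\[
F(x)=\Psi\big(\one[q_1(x)\ge0],\dots,\one[q_k(x)\ge0]\big),
\]
where $\Psi:\{0,1\}^k\to\{0,1\}$ is arbitrary and $q_1,\dots,q_k$ are real polynomials of degree at most $d$. Then
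\[
\Big|\E_sF\big(Q(G(s))\big)-\E_{x\sim\mu}F(x)\Big|\le\eps.
\]
\end{theorem}

Using part (a) of Theorem~\ref{thm:main} in place of part (b), the same proof gives seed length $2^{O(d)}\binom{\ell}{\le d}\Lambda$ without relying on~\cite{GKM18}. For $k=1$, this is $n^{o(1)}\log(1/\eps)$ whenever $d=o(\log n)$.

\subsection{From Thresholds to Product Tests}

Call a real function on $\Sigma^n$ \emph{$d$-local} if it is a sum of functions that each read at most $d$ coordinates. The next lemma combines the classical bound on integer weights~\cite{Mur71} with the Fourier expansion of an interval, as~\cite{GKM18} do for halfspaces.

\begin{lemma}\label{lem:threshold}
Let $N=(n2^b+1)^d$. If $q$ is $d$-local, then each of $\one[q\ge0]$ and $\one[q<0]$ is a linear combination of product tests of degree $d$ whose coefficients have total absolute value at most $3+N^2$.
\end{lemma}

\begin{proof}
The space of $d$-local functions is spanned by the at most $N$ indicators $\one[x_A=a]$ with $|A|\le d$. Choose a basis $\chi_1,\dots,\chi_{N'}$ from among them. Consider the polyhedron of vectors $c$ satisfying
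\[
\sum_ic_i\chi_i(x)\ge0\ \text{ whenever }q(x)\ge0,\qquad\sum_ic_i\chi_i(x)\le-1\ \text{ whenever }q(x)<0.
\]
It is nonempty, since a large positive multiple of $q$ satisfies the constraints. It contains no line, since the $\chi_i$ are independent. So it has a vertex, which solves a nonsingular $N'\times N'$ system with matrix entries in $\{0,1\}$ and right side in $\{0,-1\}$. Multiply this vertex by the absolute value of the determinant. By Cramer's rule, we obtain integers $c_i$ with $|c_i|\le N!$. The function $q'=\sum_ic_i\chi_i$ satisfies $\one[q'\ge0]=\one[q\ge0]$ and $|q'|\le B$, where $B=N\cdot N!$.

Let $m=2B+1$, and expand the indicator of $\{0,\dots,B\}\subseteq\mathbb Z_m$ in characters. This gives
\[
\one[q(x)\ge0]=\sum_{j=0}^{m-1}a_j\exp\big(2\pi\mathrm{i}\,jq'(x)/m\big).
\]
Each exponential is a product test of degree $d$. We have $|a_0|\le1$, and for $j\ne0$ summing a geometric series gives
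\[
|a_j|\le\frac{1}{m\,|\sin(\pi j/m)|}\le\frac{1}{2\min(j,m-j)}.
\]
Hence $\sum_j|a_j|\le2+\ln B\le2+N^2$. The complementary indicator needs one more constant term.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ptf}}

Let $b=\lceil\log(2n(2kd+1)/\eps)\rceil$. Identify $\Sigma$ with the midpoints of the $2^b$ equal subintervals of $(0,1)$.

\paragraph{Discretization.}
We compare $F(Q(t))$ for $t$ uniform in $(0,1)^n$ and for $t$ uniform in $\Sigma^n$, changing one coordinate at a time. Fix all coordinates but the $v$-th. Each $q_i$ becomes a univariate polynomial of degree at most $d$. Those that are not identically zero have at most $kd$ roots in total. So $\mathbb R$ splits into at most $2kd+1$ intervals, some of them single points, on which $F$ is constant.

The preimages of these intervals under $Q_v$ are intervals. The fraction of midpoints in any interval differs from its length by at most $2^{-b}$. Therefore the total change in the mean is at most $n(2kd+1)2^{-b}\le\eps/2$.

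\paragraph{Derandomization.}
Each function $t\mapsto q_i(Q(t))$ is $d$-local on $\Sigma^n$. Write $F(Q(t))$ as a sum over the at most $2^k$ sign patterns accepted by $\Psi$. The indicator of a pattern is a product of $k$ indicators of the kind in Lemma~\ref{lem:threshold}. By Observation~\ref{obs:closure}, $F(Q(t))$ is thus a linear combination of product tests of degree $d$, with coefficients of total absolute value at most $C=(2(3+N^2))^k$.

Let $G$ be the generator of Theorem~\ref{thm:main}(b) with error $\eps/(2C)$. It changes the mean by at most another $\eps/2$. Finally, $\log C=O(kd(b+\log n))$, so $b+\log(2nC/\eps)=O(d^2\Lambda)$. This gives the stated seed length. \qed

\subsection{Further Results}

\begin{corollary}\label{cor:mod}
With $b=1$, the generator of Theorem~\ref{thm:main}(b) $\eps$-fools $\one[q(x)\equiv a\pmod m]$ for all integers $m\ge2$ and $a$ and all integer polynomials $q$ of degree at most $d$.
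\end{corollary}
\begin{proof}
The indicator is the average of the $m$ product tests $\exp(2\pi\mathrm{i}\,j(q(x)-a)/m)$, for $0\le j<m$.
\end{proof}

The \emph{frustration} of a bipartition of a signed graph is the number of positive edges across it plus the number of negative edges inside its parts.

\begin{corollary}
There is an explicit multiset of $2^{\log n\cdot\widetilde O(\log(n/\eps))}$ bipartitions of $[n]$ with the following property. For every signed simple graph on $[n]$, the frustration of a random member is $\eps$-close in total variation distance to the frustration of a uniformly random bipartition.
\end{corollary}
\begin{proof}
Frustration is an integer quadratic polynomial in the indicator vector of one part, with values in $[0,n^2)$. Apply Corollary~\ref{cor:mod} with $d=2$, $m=n^2$, and error $\eps/n^2$.
\end{proof}

\section{Seed Length Lower Bounds}

The dependence on $S$ and on $\log(1/\eps)$ in our generator is optimal.

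\begin{proposition}\label{prop:lb}
Let $G:\{0,1\}^r\to\Sigma^n$ and $\eps<1/2$.
\begin{enumerate}
\item If $S\le nb$ and $G$ preserves the transcript of every one-pass labeled sketch with $S$-bit state up to total variation distance $\eps$, then $r\ge S-1$.
\item If $G$ $\eps$-fools every product test of degree one, then $r\ge\min(nb,\lceil\log(1/\eps)\rceil-1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For the first part, take the sketch over $\mathbb F_2^S$ that copies the first $S$ label bits. Under $G$, its state takes at most $2^r$ values, so the distance from uniform is at least $1-2^{r-S}$.

For the second part, let $t$ be the stated minimum and suppose $r<t$. Some value of the first $t$ label bits never occurs. Its indicator is a product test of degree one with uniform mean $2^{-t}>\eps$, a contradiction.
\end{proof}

We do not know whether the factor $\binom{\ell}{\le d}$ can be removed. In particular, we do not reach the seed length $O(d\log n+\log(1/\eps))$ that a random function achieves for degree-$d$ PTFs on the cube.

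\appendix
\section{Standard Technical Tools}

Small-bias spaces were introduced by Naor and Naor~\cite{NN93}. We use the powering construction over the field $\mathbb F_2[X]/(X^h+X^{h/2}+1)$, where $h=2\cdot3^t$.

\begin{proposition}[\cite{AGHP92}]\label{prop:bias}
For every $h=2\cdot3^t$ and $r\ge1$, there is a map $w:\{0,1\}^{2h}\to\{0,1\}^r$ whose output on a uniform input is $(r/2^h)$-biased. Each output bit can be computed in time $\poly(h,\log r)$ and space $O(h+\log r)$.
\end{proposition}

\begin{proposition}[\cite{GKM18}]\label{prop:gkm}
For all $m,n$ and $\delta\in(0,1/2)$, there is an explicit generator with output in $[m]^n$ and seed length $O(\log(mn/\delta)\cdot(\log\log(mn/\delta))^2)$ that $\delta$-fools every function $\prod_{v=1}^nf_v(x_v)$ with $f_v:[m]\to\D$.
\end{proposition}

\end{document}
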